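# A Liouville theorem for the KPZ line ensemble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a line ensemble with the exponential Brownian Gibbs property, whose top curve decays faster than linearly, is a mixture of affine shifts of KPZ line ensembles. No parabolic shape is assumed. This proves, in a stronger form, the positive-temperature analogue of the Aggarwal–Huang characterization, which was conjectured by Dauvergne and Syed. We also prove that the KPZ line ensemble is an extremal Gibbs measure, and we settle the two rigidity conjectures of Dauvergne and Syed.

## 1. Introduction

A line ensemble is a random element $L=(L_k(x))$ of $C(\mathbb N\times\mathbb R)$. Its *gaps* are $r_k=L_{k+1}-L_k$.

For a box $\Lambda=\{1,\dots,n\}\times(u,v)$ and a configuration $\omega$, define a law $\gamma_\Lambda(\cdot|\omega)$ as follows. Off $\Lambda$, keep $\omega$. On $\Lambda$, sample $n$ independent standard Brownian bridges with endpoints given by $\omega$, and reweight by
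$$\exp\Big(-\sum_{k=1}^n\int_u^v e^{r_k(x)}\,dx\Big).$$
We call $L$, or its law, *Gibbs* if these kernels are its conditional laws given the outside of each box. This is the $\mathbf H$-Brownian Gibbs property with $\mathbf H(x)=e^x$. It is preserved by translating or reflecting $x$, and by adding one affine function to all curves.

The KPZ$_t$ line ensemble $\mathcal H^t$, $t>0$, was constructed by Corwin and Hammond [CH]; we use the normalization of [Ni, DS]. Its top curve is the narrow wedge solution of the KPZ equation at time $t$. We use only the following facts about it.

**(K)** $\mathcal H^t$ is Gibbs, and $x\mapsto\mathcal H^t_1(x)+x^2/2t$ is stationary [ACQ] and ergodic [CKNP].

### Previous results

Aggarwal and Huang [AH] proved that a non-intersecting Brownian Gibbs ensemble with an asymptotically parabolic top curve is the parabolic Airy line ensemble, up to an independent affine shift. At positive temperature, the best characterization I know is Dimitrov's [D1]. It requires the entire law of the top curve.

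Dauvergne and Syed [DS] proved that $\mathbb E\,e^{\mathcal H^t_{n+1}(x)-\mathcal H^t_n(x)}=n/t$, and located $\mathcal H^t_n(0)$ up to an error $o(n^{3/4+\epsilon})$. In [DS, §1.3] they made three conjectures.

1. Almost surely, $\mathcal H^t_{n+1}(0)-\mathcal H^t_n(0)=\log(n/t)+o(1)$.
2. Almost surely, $\mathcal H^t_n(x)-\mathcal H^t_n(0)\to-x^2/2t$ uniformly on compact sets.
3. Suppose $L$ is Gibbs and, for each $\epsilon>0$, there is $K$ with $\mathbb P(|L_1(x)+x^2/2t|\le\epsilon x^2+K)\ge1-\epsilon$ for all $x$. Then $L$ is $\mathcal H^t$ up to an independent affine shift.

### New results

**Theorem 1.1.** Let $L$ be Gibbs, and suppose that $L_1(x)/|x|\to-\infty$ in probability as $|x|\to\infty$. Then there are tail-measurable random variables $T\in(0,\infty)$ and $\alpha,\beta\in\mathbb R$ such that, given the tail $\sigma$-field, $L$ has the law of
$$\big(\mathcal H^T_k(x)+\alpha x+\beta\big)_{k,x}.$$
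Moreover, the law of each $\mathcal H^t$ is an extremal Gibbs measure.

The hypothesis is also necessary for this representation. The theorem excludes, for example, decay of order $|x|^{3/2}$ or $|x|^3$. At zero temperature, the impossibility of superquadratic decay is left open in [AH, §1.1].

**Corollary 1.2.** If $L$ is Gibbs and $L_1(x)/x^2\to-1/2t$ in probability, then $L\overset d=\mathcal H^t+\alpha x+\beta$ with $(\alpha,\beta)$ independent of $\mathcal H^t$. In particular, conjecture 3 holds.

**Theorem 1.3.** Conjectures 1 and 2 hold. In addition, if $t>t'$, then $\mathcal H^t$ and $\mathcal H^{t'}$ can be coupled so that
$$\mathcal H^t_{k+1}-\mathcal H^t_k\le\mathcal H^{t'}_{k+1}-\mathcal H^{t'}_k\quad\text{on $\mathbb R$, for all $k$.}$$

### Method

The strategy comes from Dimitrov's proof that the Airy wanderer line ensembles are extremal [D2]. One builds monotone couplings by driving two dynamics with the same noise. One then compares the unknown ensemble with one of slightly different curvature, using rigidity of the deep curves, and lets the difference tend to zero. We do this for the gaps in §§6–7. Gap monotonicity was introduced at zero temperature in [AH], and coupled Langevin dynamics were used for gradient fields in [FS].

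In [D2], rigidity comes from exact formulas. Here it must come from the Gibbs property alone, and this occupies §§2–5. We use log-concavity, as Wu [Wu] did for line ensembles, together with the integration by parts identity and the Toda lattice picture of [DS]. The parabola is forced by a Sturm-type count of sign changes.

**Notation.** We write $\Delta f_k=f_{k+1}-2f_k+f_{k-1}$ and $D(u)=e^u-1-u\ge0$. Primes denote derivatives in $x$.

A *path* in $\mathbb Z\times\mathbb R$ consists of finitely many horizontal segments and vertical steps $(k,x)\to(k\pm1,x)$. *Components* are taken with respect to paths. If two paths intersect when drawn in the plane, they share a point of $\mathbb Z\times\mathbb R$.

## 2. An approximate Toda equation

Conditioning on the tail $\sigma$-field writes any Gibbs measure as a mixture of extremal ones. Each extremal measure is a weak limit of $\gamma_{\Lambda_n}(\cdot|\omega)$ for some $\omega$ and boxes $\Lambda_n\uparrow\mathbb N\times\mathbb R$. See [Dy] and [Ge, Ch. 7].

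We use the following classical facts. Point masses count as log-concave.

* **(L1)** Log-concavity of locally finite measures on Euclidean space is preserved by log-concave reweighting, affine images and vague limits [Pr, Bo].
* **(L2)** A real log-concave variable satisfies $\mathbb P(X\le\mathbb EX)\ge1/e$ [Gr]. If $\mathbb P(|X|\le b)\ge3/4$, then $\mathbb P(|X|>ub)\le Ce^{-cu}$ [Bo]. Hence $\|X\|_p\le C_p\|X\|_2$, and moments converge along weakly convergent sequences of log-concave laws.
* **(L3)** A law equal to $e^{-x^2/2\sigma^2}$ times a locally finite log-concave measure has all exponential moments, and variance at most $\sigma^2$ [BL].

The kernel $\gamma_\Lambda(\cdot|\omega)$ is the weak limit, as $h\to0$, of its linearly interpolated discretization on a grid of mesh $h$. The discretization has density proportional to $e^{-\mathsf H}$, where
$$\mathsf H=\sum_{k\le n}\sum_x\Big(\frac{(L_k(x+h)-L_k(x))^2}{2h}+he^{r_k(x)}\Big)\tag{2.1}$$
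is uniformly convex. For fixed $\omega$ and $\Lambda$, its density with respect to the Gaussian bridges is bounded uniformly in $h$. By a diagonal argument, every extremal measure is a weak limit of such discretizations.

Until the end of §5, $L$ has an extremal Gibbs law.

**Lemma 2.1.**

(a) Finite linear combinations of values of $L$ are log-concave.

(b) Let $Z$ be such a combination with $\mathbb Ee^Z<\infty$, and let $X=\sum_kc_k(L_k(y)-L_k(x))$. For every $u$ we have $\mathbb Ee^{Z+uX}<\infty$. Under the law tilted by $e^{Z+uX}$, the variance of $X$ is at most $\sigma^2=|x-y|\sum c_k^2$.

(c) Let $Y=\int_Ie^{r_k}$ for a bounded interval $I$. Then $\tau\mapsto\log\mathbb E\exp(-(e^\tau-1)Y)$ is concave on $[0,\infty)$.

*Proof.* Part (a) follows from (L1).

For (b), $\mathsf H-X^2/2\sigma^2$ is convex by Cauchy–Schwarz. So $e^{X^2/2\sigma^2}$ times the law of $(X,Z)$ is log-concave, and this persists in the limit. Tilt, project onto $X$, and apply (L3).

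For (c), let $Y_h$ be the Riemann sum for $Y$. Then $\mathsf H-Y_h+e^\tau Y_h$ is jointly convex in $(L,\tau)$. Integrate out $L$ by Prékopa's theorem and pass to the limit. ∎

Set $s_0=a_0=0$, and for $k\ge1$ define
$$s_k=\mathbb E(L_1+\dots+L_k),\qquad g_k=\mathbb Er_k=\Delta s_k,\qquad a_k=\mathbb Ee^{r_k},$$
$$\zeta_k=r_k-g_k,\qquad\varepsilon_k=\log a_k-g_k=\log\mathbb Ee^{\zeta_k}\ge0.$$
The functions $s_k$ are continuous by (L2).

**Lemma 2.2.** We have $s_k\in C^2$ and $-s_k''=a_k$. Consequently
$$g_k''+\Delta a_k=0.\tag{2.2}$$
For every interval $I\ni x$, with an absolute constant $C$,
$$\varepsilon_k(x)\le C(\delta+\sqrt\delta),\qquad\text{where }\delta=|I|+\Big(\int_Ia_k\Big)^{-1}.\tag{2.3}$$

*Proof.* Let $0\le\varphi\in C_c^\infty$. Under the kernel of a large box, shift $L_1,\dots,L_k$ by $u\varphi$ and differentiate the Cameron–Martin formula at $u=0$. Among the gaps, only $r_k$ changes. Averaging over the boundary condition gives $\int\varphi a_k=-\int\varphi''s_k$. Thus $a_k$ is locally integrable.

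We now drop the index $k$. Suppose $\varepsilon(x)<\infty$. The function
$$u\mapsto\log\mathbb Ee^{\zeta(x)+u(\zeta(y)-\zeta(x))}$$
is nonnegative by Jensen's inequality, and its second derivative is at most $2|x-y|$ by Lemma 2.1(b). Its square root is therefore $|x-y|^{1/2}$-Lipschitz, so
$$\big|\sqrt{\varepsilon(y)}-\sqrt{\varepsilon(x)}\big|\le|x-y|^{1/2}.\tag{2.4}$$
Hence $a$ is finite and continuous, which proves the first claim.

Put $\ell=|I|$, $P=\int_Ia$ and $P_0=\int_Ie^g$. Write
$$Y=\int_Ie^r=P_0e^{\zeta(x)}V,\qquad V=P_0^{-1}\int_Ie^{g(y)}e^{\zeta(y)-\zeta(x)}\,dy.$$
Lemma 2.1(b) gives $\mathbb EV\le e^\ell$, and Jensen's inequality gives $\mathbb E\log V\ge0$. It follows that $\mathbb P(V>e^b)\le1/10$ for $b=C(\ell+\sqrt\ell)$. Indeed, apply Markov's inequality to $V$ if $\ell\ge1$, and to $D(\log V)$ otherwise. By (L2), $\mathbb P(Y\le P_0e^b)\ge1/4$.

The concave function in Lemma 2.1(c) has value $0$ and slope $-P$ at $\tau=0$. Hence
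$$\tau P\le\log4+(e^\tau-1)P_0e^b\qquad(\tau\ge0).$$
If $\tau=\log(P/P_0)-b$ is positive, this reads $PD(-\tau)\le\log4$, so $\tau\le C(P^{-1}+P^{-1/2})$. Since $\min_I\varepsilon\le\log(P/P_0)$, the bound (2.3) follows from (2.4). ∎

Thus $s$ approximately solves the Toda equation
$$-\psi_k''=\exp(\Delta\psi_k).\tag{2.5}$$
We compare $s$ with exact solutions through the next lemma. Put $\chi(u)=C_0(u^{-1}+u^{-1/2})$, where $C_0$ is a large absolute constant.

**Lemma 2.3.**

(a) Suppose $\psi$ solves (2.5) in the interior of a box. Then every component of $\{s<\psi\}$ meets the boundary of the box.

(b) Let $J$ be an interval of length $\ell$ with endpoint $x$. Suppose $-\psi''\ge A>0$ on $J$, where $A\ell^2\le1$, and put $u=s_k-\psi$. Assume $u'(x)=0$ and $\varepsilon_k(x)>\chi(A\ell)$. Then $u>u(x)-1$ on $J$, and $u>u(x)$ at the other endpoint of $J$.

*Proof.* (a) Otherwise $s-\psi$ attains a negative minimum on the component. At a minimizer with the least $k$, we have $a_k\le-\psi_k''$ and $g_k>\Delta\psi_k$. This gives $\varepsilon_k<0$, which is impossible.

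(b) Let $P=\int_Ja_k$. If $P\ge A\ell/2$, then $\delta\le3/(A\ell)$ in (2.3), contrary to the assumption on $\varepsilon_k(x)$. So $P<A\ell/2$. At distance $d$ from $x$ we have $u-u(x)\ge Ad^2/2-Pd$, which gives both claims. ∎

## 3. The top curve is parabolic

Until the end of §5 we also assume
$$s_1(x)/|x|\to-\infty\quad\text{as }|x|\to\infty.\tag{W}$$

**Lemma 3.1.** For every $n\ge1$, $s_n(x)/|x|\to-\infty$ as $|x|\to\infty$.

*Proof.* By reflection, it suffices to rule out $\int_0^\infty a_n<\infty$ for $n\ge2$. Suppose this holds, and put
$$G=\sum_{j<n}j(n-j)g_j,\qquad Q=G'-(n-1)\int_x^\infty a_n.$$
By (2.2), $Q'=2\sum_{j<n}a_j\ge2e^{cG}$ for some $c>0$. By (W), $Q\to\infty$. So eventually $0<G'/2\le Q\le G'$, and $(Q^2)'\ge2G'e^{cG}$. Thus $G\to\infty$ and $G'^2\ge(2/c)e^{cG}-C$. This forces $G$ to blow up at a finite $x$, a contradiction. ∎

**Lemma 3.2.** Let $N\ge4$ be an integer, $z\in\mathbb R$, and $p$ an affine function. Put
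$$f(x)=s_1(x)-(N-1)\log(x-z)-p(x).$$
There are no points $z<x_1<x_2<x_3<x_4\le z+d$ with
$$f(x_1),f(x_3)<0\qquad\text{and}\qquad f(x_2),f(x_4)>C\big(1+d+\sqrt{Nd}\big).$$
Here $C$ is an absolute constant.

*Proof.* Let $w_k=k(N-k)$. Define sequences $c,b,\tilde b$ vanishing at $k=0,N$ by
$$\Delta c_k=\log w_k,\qquad\Delta b_k=-4C_0w_k^{-1/2},\qquad\Delta\tilde b_k=-4C_0w_k^{-1/4}.$$
Then $b,\tilde b\ge0$, $b_1\le C$ and $\tilde b_1\le C\sqrt N$. Put
$$\psi_k=w_k\log(x-z)+c_k+k(p(x)-c_1),\qquad\psi_k^+=\psi_k+b_k(x-z)+\tilde b_k\sqrt{x-z}.$$
The function $\psi$ solves (2.5), and $\psi_N^+=\psi_N$ is affine.

Suppose the four points exist. Then $s_1<\psi_1$ at $x_1,x_3$, and $s_1>\psi_1^++1$ at $x_2,x_4$. Consider the disjoint sets
$$\mathcal N=\{s<\psi\},\qquad\mathcal P=\{s>\psi^+\}$$
in the box $\{0,\dots,N\}\times[z_1,X]$. Neither meets row $0$. Choose $z_1$ close to $z$ and, using Lemma 3.1, choose $X$ large. We can then arrange that in rows $1,\dots,N-1$ the left side lies in $\mathcal P$ and the right side lies in $\mathcal N$.

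By Lemma 2.3(a), the points $(1,x_1)$ and $(1,x_3)$ are joined within $\mathcal N$ to a side or to row $N$.

We claim the same for $(1,x_2)$ and $(1,x_4)$ within $\mathcal P$. If not, $u=s-\psi^+$ attains a maximum greater than $1$ on the component, at an interior point $(k,x)$. Put $A=w_k/(9(x-z)^2)$ and $\ell=A^{-1/2}\le2(x-z)$. At $(k,x)$,
$$a_k\ge9A,\qquad g_k\le\Delta\psi_k^+<\log(9A)-\chi(A\ell).$$
Also $-(\psi_k^+)''\ge A$ on $[x,x+\ell]$. By Lemma 2.3(b), $u_k>0$ on this interval. So the interval ends before $X$ and lies in the component. But also $u_k(x+\ell)>u_k(x)$, contradicting maximality.

We now have four paths, and consecutive ones are disjoint. Order the boundary by following the left side from row $1$ to row $N$, then row $N$, then the right side back to row $1$. By planarity, the endpoints $y_1,\dots,y_4$ of the paths occur in this order. Since $y_1\in\mathcal N$ and $y_4\in\mathcal P$, all four lie in row $N$. The concave function $s_N-\psi_N$ then has signs $+,-,+$ at $y_2,y_3,y_4$. This is impossible. ∎

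For $J=[x-h,x+h]$, put
$$\kappa(J)=\frac{2s_1(x)-s_1(x-h)-s_1(x+h)}{h^2}.$$

**Proposition 3.3.** There is $\lambda\in(0,\infty)$ such that $\kappa(J)\to\lambda$ as $|J|\to\infty$, uniformly in the position of $J$.

*Proof.* Call two intervals *neighbours* if they meet in exactly one point and their length ratio lies in $[1/2,2]$. Let $J$ have half-length $h\ge1$. Put $\kappa=\kappa(J)$ and $\rho=(h\kappa)^{-1/5}$. We claim that for a large absolute constant $K$ and all sufficiently small $\rho$,
$$\kappa(\tilde J)\ge(1-(2K+13)\rho)\kappa\quad\text{for every neighbour $\tilde J$ of $J$.}\tag{3.1}$$

By reflection, assume $\tilde J$ lies to the right of $J$. Place $z$ at distance $h/\rho$ to the left of $J$, and let
$$N-1=\lfloor(1-K\rho)\kappa h^2/\rho^2\rfloor.$$
On $J\cup\tilde J$, the quantity $(N-1)/(x-z)^2$ lies between $(1-(K+13)\rho)\kappa$ and $(1-K\rho)\kappa$.

Let $\sigma_1,\dots,\sigma_4$ be the chord slopes of $s_1-(N-1)\log(x-z)$ on the four halves of $J$ and $\tilde J$. If (3.1) fails, then both $\sigma_1-\sigma_2$ and $\sigma_4-\sigma_3$ are at least $2m$, where $m=K\rho\kappa h/4$.

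Merge the last two halves if $\sigma_2\le\sigma_3$, and merge the first two otherwise. This gives three consecutive intervals. The middle one is shortest and has length at least $h/2$. Its chord slope $\sigma$ is smaller than the other two by at least $m$.

Subtract the line of slope $\sigma+m/2$ through the midpoint of the middle chord. At the four endpoints, the resulting values have signs $-,+,-,+$ and absolute values at least
$$mh/8=Kh\rho^{-4}/32.$$
We may take $d=7h/\rho$ in Lemma 3.2, and $N\le2h\rho^{-7}$. The threshold in that lemma is then at most $Ch\rho^{-4}$. For large $K$ this is a contradiction, which proves (3.1).

Any two intervals $I,\tilde I$ of half-length at least $h$ are joined by a chain of neighbours of half-length at least $h$, with boundedly many members at each dyadic scale. To see this, take $R$ much larger than the diameter of $I\cup\tilde I$. Move right from each interval, doubling lengths until they lie in $[R,2R)$. Continue with boundedly many lengths in $[R,2R]$ to a common endpoint $y$, and join the two chains through $[y,y+R]$.

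Suppose $h\ge1$ and $h\kappa(I)$ is large. Apply (3.1) along the chain. The errors form a geometric series, so by induction $\kappa$ stays above $\kappa(I)/2$, and
$$\kappa(\tilde I)\ge\big(1-C(h\kappa(I))^{-1/5}\big)\kappa(I).$$
By (W), $h\kappa([-h,h])\to\infty$. So $\kappa$ is bounded below on all long intervals. The last display then shows that $\kappa(\tilde I)/\kappa(I)=1+O(h^{-1/5})$ for any two intervals of half-length at least $h$. This proves the proposition. ∎

We call $\lambda$ the *curvature* of $L$. In particular, $s_1(x)=-\lambda x^2/2+o(x^2)$.

## 4. Exact Toda solutions

For a solution $\bar s$ of (2.5), write $\bar g=\Delta\bar s$ and $\bar a=e^{\bar g}$. Then $\bar a$ solves
$$(\log\bar a_k)''+\Delta\bar a_k=0\tag{4.1}$$
in rows at distance at least two from the boundary rows. If $\bar s_0=0$, this also holds in row $1$, with $\bar a_0=0$. A *subsolution* of (4.1) satisfies it with $\ge$, and a *supersolution* with $\le$. Both must be positive in interior rows, and may vanish in boundary rows.

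**Lemma 4.1.** Consider the box $\{p,\dots,q\}\times[x_0-X,x_0+X]$. Let $A_k\ge0$ be affine in $k$. For $p<k<q$, let $0<\ell_k\le X$ satisfy $0<A_k\ell_k^2\le1$. Then (2.5) has a solution $\bar s$ equal to $s$ on the boundary of the box, and
$$0\le s_k-\bar s_k\le\tfrac12A_kX^2+2(k-p)\sum_{p<j<q}\chi(A_j\ell_j).$$

*Proof.* Minimize the coercive convex functional
$$\sum_{p<k\le q}\frac12\int(u_k'-u_{k-1}')^2+\sum_{p<k<q}\int\big(e^{g_k+\Delta u_k}-a_k\Delta u_k\big)$$
over $u_k\in H_0^1$ with $u_p=u_q=0$. The Euler–Lagrange equation says that the Dirichlet Laplacian in $k$ annihilates $u''+e^{g+\Delta u}-a$. This vector therefore vanishes, and $\bar s=s+u$ solves (2.5). Lemma 2.3(a) gives $s\ge\bar s$.

Let $b_p=b_q=0$ and $\Delta b_k=-2\chi(A_k\ell_k)$, and put
$$\psi_k=\bar s_k+\tfrac12A_k\big(X^2-(x-x_0)^2\big)+b_k.$$
A positive maximum of $s-\psi$ would be interior. There $a_k\ge\bar a_k$ and $g_k\le\bar g_k-2\chi(A_k\ell_k)$. An interval of length $\ell_k$ fits on one side of this point, so Lemma 2.3(b) contradicts maximality. Thus $s\le\psi$, which gives the upper bound. ∎

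We call $\bar s$ the *replacement* of $s$ in the box.

**Lemma 4.2.** Let $\check a$ be a subsolution and $\hat a$ a supersolution of (4.1) in a box. Then every component of $\{\check a>\hat a\}$ meets the boundary.

*Proof.* Suppose a component does not. Let $U=\log(\check a/\hat a)$ and $W=\check a-\hat a$ on it, and $U=W=0$ elsewhere. Then $U_k''+\Delta W_k\ge0$ as distributions. The function $W$ is nonnegative and vanishes in the boundary rows, so the sum of $\Delta W_k$ over interior rows is at most $0$. Thus $\sum_kU_k$ is convex. It is nonnegative and vanishes at both ends, so it is zero. This is a contradiction. ∎

The next proof is a discrete version of the Courant–Lebesgue argument. Averages over boxes use counting measure in the first variable and Lebesgue measure in the second.

**Lemma 4.3.** Let $m$ be large, and let $v_k''+\Delta e^{v_k}=0$ in the box $|k|,|y|\le m$. If the average $\epsilon$ of $D(v)$ over the box is below a small absolute constant, then $|v|\le C\sqrt\epsilon$ on $|k|,|y|\le m/4$.

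*Proof.* Let $F(u)=\max(-1,\min(u,1))$ and $f=F(v)$. Put
$$\Phi(v)=\int_0^vF(u)\,du,\qquad\Theta(v)=\int_0^vF(u)e^u\,du.$$
Each of $F^2,\Phi,\Theta$ lies between $0$ and $CD$. The equation gives
$$\begin{aligned}\Phi(v_k)''+\Delta\Theta(v_k)&=f_k'^2+\sum_\pm\int_{v_k}^{v_{k\pm1}}(F(u)-F(v_k))e^u\,du\\&\ge f_k'^2+\frac{(f_{k+1}-f_k)^2}{2e}.\end{aligned}$$
Test against a cutoff whose second derivatives are $O(m^{-2})$. This gives
$$\sum_{|k|\le m/2}\int_{-m/2}^{m/2}\big(f_k'^2+(f_{k+1}-f_k)^2+m^{-2}f_k^2\big)\,dy\le C\epsilon.$$
Choose a row and a column in each of the ranges $\pm[m/4,m/2]$ contributing at most $C\epsilon/m$. By Cauchy–Schwarz, $f^2\le C\epsilon$ along these four lines. So $|v|\le C\sqrt\epsilon$ on the boundary of the rectangle they form. Apply Lemma 4.2, comparing with constants. ∎

## 5. Rigidity of the deep gaps

**Proposition 5.1.** As $k\to\infty$,
$$\sup_x|g_k(x)-\log(\lambda k)|\to0.\tag{5.1}$$
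For all large $k$, all $x$ and all $u>0$,
$$\mathbb P(|\zeta_k(x)|>u)\le Ce^{-cuk^{1/8}}.\tag{5.2}$$
For each fixed $k$,
$$\sup_x\int_x^{x+1}\mathbb E|r_k(y)|\,dy<\infty.\tag{5.3}$$

*Proof.* We work around an arbitrary centre, translated to $0$. All estimates, and all thresholds implicit in the word "large", are uniform in the centre, because Proposition 3.3 is uniform.

Let $Q(n)=\{1\le k\le n,\ |x|\le\sqrt n\}$. Let $\bar s$ be the replacement in $\{0,\dots,N\}\times[-\sqrt N,\sqrt N]$. Lemma 4.1, with $A_k=kN^{-1/5}$ and $\ell_k=A_k^{-1/2}$, gives
$$|s_k-\bar s_k|\le CkN^{4/5}.\tag{5.4}$$
By Proposition 3.3, the concave functions $N^{-1}\bar s_1(\xi\sqrt N)$ converge to $-\lambda\xi^2/2$, modulo affine functions. Hence
$$\bar a_1(\xi\sqrt N)\,d\xi\to\lambda\,d\xi\quad\text{vaguely on }(-1,1).\tag{5.5}$$

**Step 1: a sharp lower bound for $\bar a$.** Let $S(\nu)$ be the statement that, for some $\theta\in(0,1/2)$ and all large $N$, we have $\bar a_k\ge\nu k$ on $Q(\theta N)$. Clearly $S(0)$ holds. We show that $S(\nu)$ holds for every $\nu<\lambda$.

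Suppose instead that $\nu_*=\sup\{\nu:S(\nu)\}<\lambda$. Fix $\nu_*<\lambda_1<\lambda_2<\lambda$, and define $M>1$ by $\lambda_2(1-1/M)=\lambda_1$. Equation (4.1) has the explicit solutions
$$\hat a^{b,n}_k(x)=bk(1-k/n)\sec^2\big(x\sqrt{b/n}\big),\qquad|x|<\tfrac\pi2\sqrt{n/b}.$$
Put $C_1=\frac\pi2\sqrt{M/\lambda_2}$ and $C_2=2C_1+2$. For any fixed $\theta\in(0,1/2)$, let $m=\lfloor\theta N/C_2^2\rfloor$.

*Claim.* Let $N$ be large. Let $\check a$ be a subsolution in $\{0,\dots,m\}\times[-C_2\sqrt m,C_2\sqrt m]$ with $0\le\check a_k\le\lambda_1k$ and $\check a_m\le\bar a_m$. Then $\check a\le\bar a$ on $Q(m)$.

By (5.5), there are points $x_\pm\in\pm[(C_1+1)\sqrt m,(C_1+2)\sqrt m]$ with $\bar a_1(x_\pm)>\lambda_2$. Compare $\bar a$ with $\hat a^{\lambda_2,Mm}(\cdot-x_\pm)$ in rows $0,\dots,m$. In rows $k\ge1$, this function blows up at distance $C_1\sqrt m$ from $x_\pm$. So Lemma 4.2 gives a path from $(1,x_\pm)$ to row $m$ along which $\bar a_k>\lambda_1k$. The two paths lie in $\sqrt m<\pm x<C_2\sqrt m$.

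If $\check a>\bar a$ somewhere in $Q(m)$, Lemma 4.2 gives a path in $\{\check a>\bar a\}$ from that point to a side of the box. It must meet one of the two previous paths, contradicting $\check a_k\le\lambda_1k$. This proves the claim.

Taking $\check a=\hat a^{b,m}$ with $b$ small gives $\bar a_k\ge bk/2$ on $Q(m/2)$. So $\nu_*>0$.

Now let $\nu\in(\nu_*/2,\nu_*)$, and take $\theta$ from $S(\nu)$. Define $b>0$, independently of $\nu$, by
$$b\cosh(6C_2\sqrt\lambda)=\min(\nu_*/2,\lambda_1-\nu_*).$$
Put
$$\check a_k(x)=\nu k+bk(1-k/m)^2\,\mathsf c(x),\qquad\mathsf c(x)=\cosh\big(6x\sqrt{\nu/m}\big).$$
The second summand is at most the first. Direct differentiation therefore gives
$$(\log\check a_k)''+\Delta\check a_k\ge\frac{b\,\mathsf c(x)}m\Big(9\big(1-\tfrac km\big)^2+6\tfrac km-4\Big)>0.$$
Also $\check a_k\le\lambda_1k$ and $\check a_m=\nu m\le\bar a_m$. The claim gives $S(\nu+b/4)$, which is a contradiction for $\nu$ close to $\nu_*$.

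**Step 2: closeness on average.** Fix a large $k_0$ and put $A=\lambda k_0$. Define boxes and an excess by
$$B(m)=\{|k-k_0|\le m,\ |x|\le m/\sqrt A\},\qquad\mathcal E(m)=\operatorname*{avg}_{B(m)}\Big(\frac aA-1-g+\log A\Big).$$
Since $g\le\log a$, the integrand dominates both $D(g-\log A)$ and $D(\log(a/A))$. Define $\bar{\mathcal E}$ in the same way for a replacement $\bar s$.

The two integrands are nonnegative and differ by $-u''/A-\Delta u$, where $u=s-\bar s$. Testing against a cutoff gives, for $m\ge16$,
$$\mathcal E(m/2)\le C\bar{\mathcal E}(3m/4)+Cm^{-2}\sup_{B(m)}|s-\bar s|.\tag{5.6}$$
The same holds with $\mathcal E$ and $\bar{\mathcal E}$ interchanged.

Let $\eta>0$ be small, put $\nu=\lambda-\eta^2$, and take $\theta$ from $S(\nu)$. Below, $C$ is independent of $\eta$, and $o(1)$ refers to $k_0\to\infty$ with $\eta$ fixed.

Use the replacement of Step 1 with $n=2k_0$ and $N=\lceil n/\theta\rceil$. Then $w_k=\log(\bar a_k/\nu k)\ge0$ on $Q(n)$. Let $\varphi=\cos^2(\pi x/2\sqrt n)$ on $|x|\le\sqrt n$, and $\varphi=0$ elsewhere. Put
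$$V_k=n^{-1/2}\int\varphi\,(\bar a_k-\nu k).$$
We have $-\varphi''\le\pi^2\varphi/n$ and $w_k\le(\bar a_k-\nu k)/\nu k$. So (4.1) gives
$$\Delta V_k=-n^{-1/2}\int\varphi''w_k\le\frac{\pi^2}{\nu n}\cdot\frac{V_k}k.$$
Since $V_0=0$, induction gives $V_{k+1}-V_k\le(1+\pi^2/\nu n)^kV_1$. By (5.5), $V_1\to\eta^2$. Hence $V_k\le C\eta^2k$ for $k\le n$.

The average of $e^w-1$ over $B(\eta k_0)$ is therefore at most $C\eta$. On that box $\bar g-\log A=w+O(\eta)$, so $\bar{\mathcal E}(\eta k_0)\le C\eta$. By (5.4) and (5.6),
$$\mathcal E(\eta k_0/2)\le C\eta+o(1).\tag{5.7}$$

**Step 3: descent to the lattice scale.** Let $m\le k_0/2$ be large, and suppose $\mathcal E(m)$ is small. Now let $\bar s$ be the replacement in $B(m)$. Lemma 4.1, with $A_k=A^{5/6}$ and $\ell_k=A^{-1/2}$, gives
$$|s-\bar s|\le CA^{-1/6}m^2.$$
By (5.6), $\bar{\mathcal E}(m/2)\le C(\mathcal E(m)+A^{-1/6})$.

Apply Lemma 4.3 to $v_k(y)=\bar g_{k_0+k}(y/\sqrt A)-\log A$. It shows that the integrand of $\bar{\mathcal E}$ is at most $C(\mathcal E(m)+A^{-1/6})$ everywhere on $B(m/8)$. Using (5.6) again,
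$$\mathcal E(\tilde m)\le C\mathcal E(m)+CA^{-1/6}(m/\tilde m)^2\qquad(8\le\tilde m\le m/16).$$

Apply this along the geometric sequence $m_0=\eta k_0/2,\ m_1,\dots,m_{24}=8$. Its ratio tends to infinity and is at most $k_0^{1/24}$, so each error term is $O(k_0^{-1/12})$. There are only 24 steps. For small $\eta$ the excess therefore stays small throughout, and (5.7) gives $\mathcal E(8)\le C\eta+o(1)$. Since $\eta$ is arbitrary, $\mathcal E(8)\to0$.

**Step 4: conclusion.** By Step 3, the function $y\mapsto g_{k_0}(y/\sqrt A)-\log A$ tends to $0$ in $L^1[-8,8]$. Its second derivative $-\Delta a_{k_0}/A$ is bounded in $L^1[-8,8]$. So it tends to $0$ uniformly, which proves (5.1).

Apply (2.3) with $|I|=k^{-1/2}$, using (5.1) and $a\ge e^g$. This gives $\varepsilon_k\le Ck^{-1/4}$. Thus $\mathbb ED(\zeta_k)=e^{\varepsilon_k}-1\le Ck^{-1/4}$, and (L2) gives (5.2).

For fixed $k$, apply $S(\lambda/2)$ and (5.4) with one large fixed $N$. This gives $\inf_xg_k(x)>-\infty$. Hence
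$$|g_k|\le\mathbb E|r_k|\le2a_k-g_k\le2a_k+C_k.$$
By Proposition 3.3, the integrals of $a_1$ over unit intervals are bounded. Test $a_{k+1}=2a_k-a_{k-1}-g_k''$ against translates of a bump function. By induction, the same holds for every $a_k$. This proves (5.3). ∎

## 6. The monotone coupling

Let $\mathcal G_\lambda$ be the set of extremal Gibbs measures that satisfy (W) and have curvature $\lambda$.

**Proposition 6.1.** Let $\mu\in\mathcal G_\lambda$ and $\tilde\mu\in\mathcal G_{\tilde\lambda}$ with $\lambda<\tilde\lambda$. Then there is a coupling under which $r_k(x)\le\tilde r_k(x)$ for all $k,x$.

*Proof.* Fix an integer $J$. Let $\mathcal T$ be the optimal transport cost for the continuous nonnegative cost function
$$\sum_{j\le J}\int_{-J}^J(e^{r_j}-e^{\tilde r_j})_+\,dx.$$
The set of couplings of $\mu$ and $\tilde\mu$ is compact. So it suffices to show $\mathcal T(\mu,\tilde\mu)=0$ for every $J$.

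Take $N>2J$, the box $\Lambda=\{1,\dots,N\}\times(-N,N)$, and boundary conditions $\omega,\tilde\omega$. Discretize both kernels as in (2.1), and let $\nabla^2$ be the grid second derivative. Each discretized kernel is invariant for the Langevin diffusion
$$dL_k(x)=\big(\nabla^2L_k+e^{r_k}-e^{r_{k-1}}\big)(x)\,d\tau+\sqrt{2/h}\,dB_{k,x},\qquad e^{r_0}:=0,$$
with its own boundary condition. The diffusion does not explode, because $\mathsf H$ is uniformly convex.

Run the two diffusions in stationarity, **with the same Brownian motions**. For $1\le k<N$, the difference $\rho=r-\tilde r$ satisfies
$$\partial_\tau\rho_k=\nabla^2\rho_k+\Delta(e^r-e^{\tilde r})_k.$$
Since $\rho$ and $e^r-e^{\tilde r}$ have the same sign, for almost every $\tau$,
$$\partial_\tau\rho_+\le\nabla^2\rho_++\Delta(e^r-e^{\tilde r})_+.$$
Take expectations, average over a long time interval, and pass to a subsequential limit. The marginals are fixed, which gives tightness and uniform integrability. We obtain a coupling for which $U=\mathbb E\rho_+$ and $W=\mathbb E(e^r-e^{\tilde r})_+$ satisfy
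$$\nabla^2U_k+\Delta W_k\ge0\quad(1\le k<N),\qquad W_0=0.$$
Now let $h\to0$. The bounded densities noted after (2.1) give uniform integrability. We obtain a coupling of $\gamma_\Lambda(\cdot|\omega)$ and $\gamma_\Lambda(\cdot|\tilde\omega)$ for which $U_k''+\Delta W_k\ge0$ as distributions.

Let $w_0=w_N=0$ and $\Delta w_k=-\mathbf 1_{k\le J}$. Then $0\le w_k\le J^2$ and $w_{N-1}\le J^2/N$. Let $0\le\varphi\in C_c^\infty(-1,1)$ equal $1$ on $[-1/2,1/2]$. Testing against $w_k\varphi(x/N)$ gives
$$\sum_{j\le J}\int_{-J}^JW_j\le C_J\Big(\frac1N\int_{-N}^NW_N+\frac1{N^2}\sum_{k<N}\int_{-N}^NU_k\Big).\tag{6.1}$$

Put $\nu=(\lambda+\tilde\lambda)/2$. With subscripts $\pm$ denoting positive and negative parts, define
$$F_N^\pm(L)=\frac1N\int_{-N}^N(e^{r_N}-\nu N)_\pm+\frac1{N^2}\sum_{k<N}\int_{-N}^N(r_k-\log\nu k)_\pm.$$
The right side of (6.1) is at most $C_J\big(\gamma_\Lambda(F_N^+|\omega)+\gamma_\Lambda(F_N^-|\tilde\omega)\big)$.

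Integrate over $(\omega,\tilde\omega)\sim\mu\otimes\tilde\mu$. Optimal transport cost is jointly convex under mixtures [Vi, Theorem 4.8], so
$$\mathcal T(\mu,\tilde\mu)\le C_J\big(\mu(F_N^+)+\tilde\mu(F_N^-)\big).$$
Since $\lambda<\nu<\tilde\lambda$, the first terms of $F_N^\pm$ tend to $0$ in mean by (5.1) and (5.2). The means of the second terms are bounded by Cesàro averages of a sequence that is finite by (5.3) and tends to $0$ by (5.1) and (5.2). Hence $\mathcal T(\mu,\tilde\mu)=0$. ∎

## 7. Proofs of the main results

Under any extremal measure, Lemma 2.1(b) gives
$$\operatorname{Var}(L_1(x)-L_1(0))\le|x|.\tag{7.1}$$
In particular, $L_1(x)/x^2\to-\lambda/2$ in probability under any measure in $\mathcal G_\lambda$.

Let $L$ satisfy the hypothesis of Theorem 1.1. Along some sequence $x_j\to\infty$, we have $L_1(\pm x_j)/x_j\to-\infty$ almost surely. The same then holds under almost every extremal component. By (7.1) and the concavity of $s_1$, these components satisfy (W). Thus
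$$\text{almost every extremal component of $L$ lies in }\textstyle\bigcup_\lambda\mathcal G_\lambda.\tag{7.2}$$
By (K) and the same subsequence argument, the components of $\mathcal H^t$ lie in $\mathcal G_{1/t}$. In particular, every $\mathcal G_\lambda$ is nonempty.

**Proposition 7.1.** Any two measures in $\mathcal G_\lambda$ differ by a deterministic affine shift.

*Proof.* **Gaps.** By (2.2), (5.3) and Proposition 3.3, smooth averages of $a_k$ over growing intervals converge to $\lambda k$. Apply Proposition 6.1 to $\mu\in\mathcal G_\lambda$ and to all translates of some $\tilde\mu\in\mathcal G_{\tilde\lambda}$, where $\tilde\lambda>\lambda$. This gives $a_k(x)\le\tilde a_k(y)$ for all $x,y$, and hence $a_k(x)\le\tilde\lambda k$. Comparing from below in the same way, and letting $\tilde\lambda\to\lambda$, we find $a_k\equiv\lambda k$.

In the monotone coupling we therefore have
$$\mathbb E\big|e^{\tilde r_k(x)}-e^{r_k(x)}\big|=(\tilde\lambda-\lambda)k.$$
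Compare two measures $\mu_1,\mu_2\in\mathcal G_\lambda$ with the same $\tilde\mu$, and let $\tilde\lambda\downarrow\lambda$. This shows that their gap processes have the same law.

**Increments.** Let $M_n=n^{-1}\sum_{k\le n}L_k$. By Lemma 2.1(b), $\operatorname{Var}(M_n(x)-M_n(0))\le|x|/n$. Also, $L_1-M_n$ is a linear function of the gaps. So the centred increments of $L_1$ are $L^2$-limits of fixed linear functions of the centred gaps.

Moreover, $s_1''=-\lambda$ under both measures. After adding a linear function to $\mu_2$, the collection $\mathcal D$ of all differences $L_k(x)-L_j(y)$ therefore has the same law under $\mu_1$ and $\mu_2$.

**Height.** Couple $L\sim\mu_1$ and $\tilde L\sim\mu_2$ so that they share $\mathcal D$ and are conditionally independent given $\mathcal D$. Then $\tilde L-L$ is a random constant $c$.

Fix a box $\Lambda$ and a point $z\notin\Lambda$. Let $\mathcal D_{\rm out}$ be the collection of differences between points outside $\Lambda$. The kernels commute with vertical shifts. So $L(z)$ is conditionally independent of $\mathcal D$ given $\mathcal D_{\rm out}$, and the same holds for $\tilde L(z)$. By the construction of the coupling, it also holds for the pair $(L(z),\tilde L(z))$.

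Consequently, conditioning on an event $\{c\in E\}$ of positive probability leaves both ensembles Gibbs. By extremality, each of $L$ and $\tilde L$ is independent of $c$. Taking conditional expectations given $c$ yields $c=\mathbb E\tilde L_1(0)-\mathbb EL_1(0)$, which is deterministic. ∎

**Proof of Theorem 1.1 and Corollary 1.2.** Let $\mu_\lambda$ be the unique element of $\mathcal G_\lambda$ with $s_1(x)=-\lambda x^2/2$. The map
$$L(x)\mapsto L(x+y)+\lambda xy+\lambda y^2/2$$
preserves $\mathcal G_\lambda$ and this normalization. So $L+\lambda x^2/2$ is stationary under $\mu_\lambda$.

By Proposition 7.1, $\mathcal H^t\overset d=L+\alpha x+\beta$, where $L\sim\mu_{1/t}$ and $(\alpha,\beta)$ is independent of $L$. Stationarity in (K) forces $\alpha=0$.

The process $L_1+x^2/2t$ is stationary and integrable, so its spatial averages converge almost surely to some $\bar X$. By ergodicity in (K), $\bar X+\beta$ is constant. The two summands are independent, so $\beta$ is constant.

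Hence the law of $\mathcal H^t$ lies in $\mathcal G_{1/t}$. It is therefore extremal, and $\mathcal G_{1/t}$ consists of its affine shifts. Theorem 1.1 now follows from (7.2). The parameters of a component are read off measurably from its mean $s_1$.

In Corollary 1.2, the limit of $L_1(x)/x^2$ forces $T=t$ almost surely. ∎

**Proof of Theorem 1.3.** Since the law of $\mathcal H^t$ lies in $\mathcal G_{1/t}$, Proposition 6.1 gives the coupling. Conjecture 1 follows from (5.1), (5.2) and the Borel–Cantelli lemma.

For conjecture 2, put
$$X_n(x)=\mathcal H^t_n(x)-\mathcal H^t_n(0)+x^2/2t.$$
This is centred, by the stationarity just proved. Compare $\mathcal H^t_n$ with the average of the $j$ curves $n,\dots,n+j-1$. By (5.2), the centred difference has $L^2$-norm at most $Cjn^{-1/8}$. By Lemma 2.1(b), an increment of the average has variance at most $|x-y|/j$.

Take $j=\lceil n^{1/12}\rceil$. For $x,y$ in a fixed compact interval, (L2) and Lemma 2.1(b) give
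$$\|X_n(x)-X_n(y)\|_p\le C_p\min\big(n^{-1/24},|x-y|^{1/2}\big)\le C_pn^{-1/48}|x-y|^{1/4}.$$
For $p>48$, Kolmogorov's criterion gives $\|\sup|X_n|\|_p\le C_pn^{-1/48}$, where the supremum is over that interval. The Borel–Cantelli lemma finishes the proof. ∎
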